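\documentclass[10pt,a4paper]{amsart}
\usepackage[a4paper,margin=25mm]{geometry}
\usepackage{amsmath,amssymb,hyperref}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Hit}{\mathrm{Hit}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\ML}{\mathcal{ML}}
\newcommand{\trop}{\mathrm{trop}}
\newcommand{\cj}[2]{{}^{#1}#2}
\newcommand{\bc}{\mathbf c}

\title[The Thurston compactification of Hitchin components]{Dehn--Thurston coordinates and the Thurston compactification of Hitchin components}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
Let $\Sigma$ be a closed surface of genus at least two and $G$ a split real semisimple group of adjoint type. We prove that the Hitchin component $\Hit_G(\Sigma)$ is the interior of a closed ball on which the mapping class group acts by homeomorphisms. The boundary sphere is the projectivization of a space $\ML_G(\Sigma)$ of higher laminations. This space has a canonical integral piecewise linear structure, and it restricts on every subsurface to the tropical space of Fock and Goncharov. The Jordan projection of any closed curve differs by a bounded amount from a piecewise linear intersection function. For $G=PGL_2(\R)$ we recover Thurston's compactification. The proof constructs Dehn--Thurston coordinates in every rank, by replacing the length and twist of each pants curve with coordinates on a Coxeter double Bruhat cell.
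\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\Sigma$ be a closed oriented surface of genus $g\geq2$, and let $G$ be the group of real points of a split adjoint semisimple group of rank $r$. The Hitchin component $\Hit_G(\Sigma)$ is the component of the $G$-character variety that contains the principal Fuchsian representations. It is homeomorphic to $\R^d$, where $d=(2g-2)\dim G$ \cite{Hi}. For $\gamma\in\pi_1(\Sigma)$ we write $\ell_\gamma(\rho)$ for the Jordan projection of $\rho(\gamma)$. It lies in the closed Weyl chamber $\mathfrak a_+\subset\mathfrak a\cong\R^r$.

For $G=PGL_2(\R)$ the Hitchin component is Teichm\"uller space. Thurston completed it to a closed ball by adding projective measured laminations \cite{FLP}. On a punctured surface, laminations have two descriptions. They are the tropical points of a cluster variety, and they have Dehn--Thurston coordinates relative to a pants decomposition. Both enter Li's proof of Fock--Goncharov duality for $SL_2$ \cite{Li}, which is our starting point. There the first description indexes the canonical basis, and the second is used after punctures have been filled in.

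Fock and Goncharov extended the first description to all $G$ \cite{FG}. It needs an ideal triangulation, and so at least one puncture. In this paper we extend the second description to all $G$, and use it to carry Thurston's construction over to closed surfaces. Below, a \emph{PL map} is a continuous map that is linear, with rational coefficients, on each cone of a finite rational fan.

\begin{thm}[Theorem \ref{main}]\label{introA}
A pants decomposition $\mathcal P$ of $\Sigma$, together with finitely many auxiliary choices, determines an explicit homeomorphism
\[
\Phi_{\mathcal P}:\Hit_G(\Sigma)\longrightarrow(\R^{2r})^{3g-3}\times(\R^{\dim G-3r})^{2g-2}=\R^d .
\]
For any two such charts, $\Phi_{\mathcal P'}\circ\Phi_{\mathcal P}^{-1}$ is at bounded distance, on all of $\R^d$, from a unique PL homeomorphism of $\R^d$.
\end{thm}

Identifying the copies of $\R^d$ by these PL homeomorphisms gives a space $\ML_G(\Sigma)$, on which the mapping class group $\Mod(\Sigma)$ acts. We call its points \emph{higher laminations}.

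\begin{cor}[Corollary \ref{ball}]\label{introB}
The union
\[
\overline{\Hit}_G(\Sigma)=\Hit_G(\Sigma)\sqcup\bigl(\ML_G(\Sigma)\setminus\{0\}\bigr)/\R_{>0}
\]
has a canonical topology in which it is a closed ball of dimension $d$ with interior $\Hit_G(\Sigma)$. The group $\Mod(\Sigma)$ acts on it by homeomorphisms.
\end{cor}

The next theorem shows that the boundary has the expected geometric meaning. By a subsurface we mean a component of the complement of a nonempty multicurve.

\begin{thm}[Section \ref{applications}]\label{introC}
\leavevmode
\begin{enumerate}
\item For each subsurface $Y$ there is a PL restriction map from $\ML_G(\Sigma)$ to the Fock--Goncharov space $\mathcal X_{G,Y}(\R^t)$. Finitely many of these maps separate points.
\item The laminations whose restrictions are all integral are cut out of $\Z^d$ by one congruence condition for each pair of pants. Counting them defines a $\Mod(\Sigma)$-invariant measure in the Lebesgue class.
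\item For each $\gamma\in\pi_1(\Sigma)$, simple or not, there is a PL function $i(\gamma,\cdot):\ML_G(\Sigma)\to\mathfrak a_+$ such that $\ell_\gamma(\rho)-i(\gamma,\Phi_{\mathcal P}(\rho))$ is bounded on $\Hit_G(\Sigma)$. The identity extends to a continuous map from $\overline{\Hit}_G(\Sigma)$ onto the length spectrum compactification.
\item For $G=PGL_2(\R)$ the ball is Thurston's compactification. The Fuchsian locus and finite covers of $\Sigma$ induce embeddings of closed balls.
\end{enumerate}
\end{thm}

\subsection{Higher laminations and the Fock--Goncharov program}
For a punctured surface, the positive real points of $\mathcal X_{G,Y}$ have global coordinates with subtraction-free transition maps. Taking logarithms and adding a sphere at infinity gives a ball, and the sphere consists of projectivized tropical points \cite{FG}. The integral tropical points are the labels in the duality conjectures. In rank two, spaces of tropical points have been described by webs; see for instance \cite{DS,ISY}.

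For closed surfaces, Fock and Goncharov proposed to define laminations by cutting along a curve. In type $A$, Le \cite{Le} defined them as positive representations over a valued field, two of which are identified if they give the same lamination on every cut surface. Theorem \ref{introC}(1) shows that our space follows the same principle. To our knowledge it was not known, for any simple $G$ of rank at least two, that higher laminations complete the Hitchin component of a closed surface to a ball.

\subsection{Compactifications of Hitchin components}
The search for an analogue of Thurston's boundary is a basic problem of higher Teichm\"uller theory; see \cite{Wi}. Parreau \cite{Pa} constructed the length spectrum compactification. Related constructions are the tropical compactification of Alessandrini \cite{Al} and the real spectrum compactification of Burger, Iozzi, Parreau and Pozzetti \cite{BIPP}. Boundary points have been interpreted as actions on buildings, as mixed structures \cite{OT} and as geodesic currents \cite{Re}. These descriptions do not determine the topology of the compactification. Martone, Ouyang and Tamburelli \cite{MOT} obtained a closed ball for $PSL_2(\R)\times PSL_2(\R)$.

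Coordinates of Fenchel--Nielsen type are due to Goldman \cite{Go}, Fock and Goncharov \cite{FG}, and Bonahon and Dreyer \cite{BD}. They identify the Hitchin component with an open cone, whose walls correspond to collisions of eigenvalues along pants curves. Transverse curves become arbitrarily long near these walls. Obtaining estimates that hold uniformly up to the walls is the main difficulty of this paper.

There is a parallel question about the dual boundary complex of the complex character variety \cite{MMS}, with recent progress for $SL_2$ and $GL_2$ in \cite{AB,HS}. We do not use those results.

\subsection{Collars and Coxeter double Bruhat cells}
The monodromy along a closed curve can be written in two ways. In a frame transverse to the curve it is a totally nonnegative product $p\,h\,q$ of an upper unipotent, a diagonal and a lower unipotent element. Seen from the left or the right of the curve, it is a triangular element $ut$ or $tw$. We replace $u$ and $w$ by products of one simple root element for each simple root, keeping their additive characters $\chi_i$ fixed. These characters are the potentials of Goncharov and Shen \cite{GS15}, which generalize the horocycle lengths of \cite{Li}. The modified monodromy lies in a Coxeter double Bruhat cell. Modulo conjugation by the torus it has $2r$ positive parameters, and their logarithms are our coordinates for the curve.

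The collar theorem (Theorem \ref{collarthm}) says that, up to bounded factors, the transverse parameters and the new ones are subtraction-free functions of each other. It rests on two estimates which do not deteriorate when eigenvalues collide: a rate of convergence to the attracting flag, and a bound for conjugators between regular triangular elements.

Coxeter double Bruhat cells are familiar as phase spaces of relativistic Toda systems \cite{HKKR,GSV}. The idea that such a cell governs cutting along a curve is due to Schrader and Shapiro \cite{SS}, who isolate it by cluster mutations for $PGL_n$. We isolate it only up to bounded error. This suffices for the boundary, and it works for every $G$.

\subsection*{AI disclosure}
This paper was written by an AI system.

\section{Preliminaries}

\subsection{Subtraction-free maps and control}
A map $R:\R_{>0}^a\to\R_{>0}^b$ is \emph{subtraction-free} if each component is a ratio of nonzero polynomials with nonnegative coefficients. Then $\log\circ R\circ\exp$ is at bounded distance from the tropicalization $R^{\trop}$, which is a PL map with integer coefficients. Every PL map is Lipschitz.

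\begin{defn}
Let $f$ and $f'$ be finite lists of positive functions on a set $Z$. We write $f\approx f'$ if the lists have the same length and $\log f-\log f'$ is bounded on $Z$. We say that $f$ \emph{controls} $f'$, and write $f'\preceq f$, if $f'\approx R\circ f$ for a subtraction-free map $R$. We write $f\asymp f'$ if each list controls the other.
\end{defn}

Subtraction-free maps preserve $\approx$, so control is transitive. Throughout, implied constants may depend on $G$, on the types of the words involved and on topological choices. They never depend on real parameters or on a representation.

\subsection{Words and galleries}
Fix a pinning of $G$, with opposite Borel subgroups $B=HU$ and $B^-=HU^-$, simple roots $\alpha_i$, and root subgroups $x_i(s)\in U$, $y_i(s)\in U^-$. Since $G$ is adjoint, the $\alpha_i$ are coordinates on $H$. Let $H_{>0}$ be the set where they are all positive, and $H_{>1}$ the set where they all exceed $1$. We write $\cj hv=hvh^{-1}$. A flag is a Borel subgroup, and $kF$ denotes the conjugate of a flag $F$ by $k\in G$. The additive characters $\chi_i$ of $U$ and $U^-$ are given by $\chi_i(x_j(s))=\chi_i(y_j(s))=\delta_{ij}s$. Transposition $\top$ is the anti-automorphism that fixes $H$ and exchanges $x_i(s)$ with $y_i(s)$.

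An \emph{$x$-word} of type $(i_1,\dots,i_m)$ is a formal product $x_{i_1}(s_1)\cdots x_{i_m}(s_m)$ with real parameters. It is \emph{positive} if all $s_j>0$, and \emph{full} if every index occurs. We define $y$-words in the same way. We use one symbol for a word and its value in $G$, and $v_{\leq j}$ for the first $j$ letters of $v$. Positive words whose type is a reduced word for the longest Weyl element $w_0$ parametrize the sets $U_{>0}$ and $U^-_{>0}$. An element of either set is always regarded as a word of one fixed such type.

\begin{thm}[Lusztig \cite{Lu}; Berenstein--Zelevinsky \cite{BZ97}]\label{lusztig}
\leavevmode
\begin{enumerate}
\item The values of positive $x$-words form a closed submonoid $U_{\geq0}$ of $U$. If the type of a positive word contains a reduced word for $w_0$ as a subword, its value lies in $U_{>0}$ and is a subtraction-free function of its parameters.
\item The equation $nB^-=n^\flat B$ defines a bijection $n\mapsto n^\flat$ from $U_{>0}$ to $U^-_{>0}$, subtraction-free in both directions.
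\item Every element of $G_{>0}=U_{>0}H_{>0}U^-_{>0}=U^-_{>0}H_{>0}U_{>0}$ fixes a unique flag in $U^-_{>0}B$.
\end{enumerate}
\end{thm}

Consider a formal product of $x$-letters, $y$-letters and elements of $H$. Its \emph{left gallery} is the sequence of flags $\Pi B^-$, where $\Pi$ runs over the empty prefix and the prefixes ending in an $x$-letter. Its \emph{right gallery} is the sequence $\Pi B$, where $\Pi$ runs over the empty prefix and the prefixes ending in a $y$-letter. An $x$-word of given type is determined by its left gallery. For $b\in B^-$, let $b*v$ be the $x$-word of the same type as $v$ whose left gallery is the image under $b$ of that of $v$, when such a word exists. This is a partial action of $B^-$.

To \emph{rewrite} a formal product is to move elements of $H$ past letters, to commute $y_i$ with $x_j$ for $i\ne j$, and to apply
\begin{equation}\label{commute}
y_i(a)\,x_i(s)=x_i\Bigl(\frac s{1+as}\Bigr)\,\alpha_i^\vee(1+as)^{-1}\,y_i\Bigl(\frac a{1+as}\Bigr)
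\end{equation}
or the same identity with $x_i,y_i$ exchanged and $\alpha_i^\vee$ inverted. Rewriting changes neither the value nor the two galleries. On positive words it is subtraction-free in both directions.

\begin{lem}\label{apex}
Let $v$ be an $x$-word and $\eta$ a $y$-word.
\begin{enumerate}
\item If both are positive, then $\eta*v$ is positive and subtraction-free in $(\eta,v)$.
\item If $v$ is positive and $\nu\in U^-_{>0}$, then $v\nu B=\zeta B$ with $\zeta\in U^-_{>0}$. The word $\zeta^{-1}*v$ is positive and subtraction-free in $(v,\nu)$.
\item There is $\delta>0$, depending only on the types, with the following property. If $|as|\leq\delta$ for all letters $y_i(a)$ of $\eta$ and $x_i(s)$ of $v$ with the same index, then $\eta*v$ exists, and its parameters are those of $v$ multiplied by numbers in $[1/2,2]$. The same holds with $x$ and $y$ exchanged.
\end{enumerate}
\end{lem}
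\begin{proof}
For (1), rewrite $\eta v$ with the $x$-letters first. For (2), rewrite $v\nu$ as $\zeta\tilde v h$. Then $\zeta*\tilde v=v$. For (3), rewriting $\eta v$ uses \eqref{commute} a fixed number of times, and each use multiplies parameters by $1+O(\delta)$.
\end{proof}

\subsection{Positive configurations and Hitchin representations}\label{FGfacts}
We recall what we need from \cite[Sections 5--7]{FG}.

Let $g_1,\dots,g_k\in U_{>0}\sqcup U^-_{>0}$. The flags $g_1\cdots g_jB^-$ and $g_1\cdots g_jB$, for $0\leq j\leq k$, label the vertices of a $(k+2)$-gon triangulated by a strip. A tuple of flags is \emph{positive} if it is conjugate to one of this form. Positivity does not depend on the shape of the strip. It is preserved by dihedral symmetries and by passing to subtuples.

Each triangulation of the polygon gives coordinates identifying the space of conjugacy classes of positive tuples with a positive orthant. A triangle $(B,B^-,uB^-)$ carries the class of $u$ in $U_{>0}/H_{>0}$. The diagonal joining $B$ to $B^-$ in a quadrilateral $(B,n_1B^-,B^-,n_2B^-)$, with $n_1,n_2\in U$, carries the $r$ numbers
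\begin{equation}\label{edge}
|\chi_i(n_2)/\chi_i(n_1)| .
\end{equation}
These coordinate systems, and the strip parameters $(g_1,\dots,g_k)$ modulo $H_{>0}$, are all related by subtraction-free maps. The coordinates of a subtuple are subtraction-free in those of the tuple. When a positive tuple appears in a relation $\preceq$, it stands for any of these lists of coordinates.

For a punctured surface $Y$, a point of $\mathcal X_{G,Y}(\R_{>0})$ is a local system with a positive equivariant assignment of flags to the punctures of the universal cover. The triangle and edge coordinates of an ideal triangulation form a global chart $X_Y$, which controls every finite tuple of these flags. The monodromy around a puncture fixes the flag there, and so has a class in $B/U=H$. We call its logarithm the \emph{boundary length}. After a change of chart that is subtraction-free in both directions, the boundary lengths are linear in $\log X_Y$; one may take the cluster Poisson coordinates of \cite{GS19}.

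A Hitchin representation $\rho$ has a positive equivariant map $\xi$ from the circle $\partial\pi_1(\Sigma)$ to the flag variety \cite{La,FG}. For $\gamma\neq1$, it sends the attracting and repelling points $\gamma^\pm$ to the attracting and repelling flags of $\rho(\gamma)$.

Let $\bc$ be a nonempty multicurve, that is, a set of disjoint, essential, pairwise non-isotopic simple closed curves. A \emph{piece} is a component of the complement of its preimage in the universal cover. Orient each boundary line of a piece so that the piece lies on its left. The forward endpoints of these lines are the \emph{vertices} of the piece. Restricting $\xi$ to vertices defines a point of $\mathcal X_{G,Y}(\R_{>0})$ for each component $Y$ of $\Sigma\setminus\bc$. In this way $X_Y$ becomes a list of functions on $\Hit_G(\Sigma)$.

\begin{thm}[Fock--Goncharov {\cite[Section 7]{FG}}]\label{gluing}
The image of $\Hit_G(\Sigma)\to\prod_Y\mathcal X_{G,Y}(\R_{>0})$ is the set on which the two boundary lengths at each curve of $\bc$ have the form $\ell$ and $-w_0\ell$, with $\ell$ in the open chamber $\mathfrak a_+^\circ$. Twisting along the curves gives a simply transitive action of $H_{>0}^{\bc}$ on each fibre.
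\end{thm}

\section{Collars and their split forms}

\subsection{Two descriptions of a collar}
\begin{defn}
A \emph{collar} is a formal product $M=p\,h\,q$, where $p$ is a positive full $x$-word, $h\in H_{>0}$, and $q$ is a positive full $y$-word. A \emph{split collar} is a triple $(t,u,w)$, where $t\in H_{>1}$, $u$ is a positive full $x$-word, and $w$ is a positive full $y$-word.
\end{defn}

For a split collar put
\[
n=\cdots\,\cj{t^{-2}}u\;\cj{t^{-1}}u,\qquad \nu=\cj tw\;\cj{t^2}w\,\cdots .
\]
Both products converge. They are the unique solutions in $U$ and $U^-$ of
\begin{equation}\label{diagonalize}
ut=n^{-1}tn,\qquad tw=\nu t\nu^{-1},
\end{equation}
and they lie in $U_{>0}$ and $U^-_{>0}$ by Theorem \ref{lusztig}(1). We define the left and right galleries of $(t,u,w)$ to be
\[
(n\,u_{\leq j}B^-)_j\qquad\text{and}\qquad(\nu^{-1}t\,w_{\leq j}B)_j .
\]
Each runs from a flag to its image under $t$. In the same way, each gallery of a collar $M$ runs from a flag to its image under $M$.

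\begin{prop}\label{split}
For fixed types there is an $H_{>0}$-equivariant bijection from split collars to collars with the following properties.
\begin{enumerate}
\item Some element of $G$ conjugates $t$ to $M$ and carries the galleries of $(t,u,w)$ to those of $M$.
\item The parameters of $M$ are subtraction-free in $(t,u,w,n,\nu)$.
\item Up to conjugation by $H_{>0}$, the collar $M^\top$ corresponds to $(t,w^\top,u^\top)$.
\end{enumerate}
\end{prop}
\begin{proof}
Rewrite $\nu n=\mu b$ with $\mu\in U_{>0}$ and $b\in H_{>0}U^-_{>0}$. Put $k=bn^{-1}=\mu^{-1}\nu$. Then
\[
ktk^{-1}=b\,ut\,b^{-1}=\mu^{-1}\,tw\,\mu .
\]
Let $p=b*u$, and define $h$ and $q$ by rewriting $tw\mu=\mu'hq$. The element $ktk^{-1}$ lies in both $pB^-$ and $Uhq$, so it equals $phq$. This defines $M$. Property (1) holds because rewriting preserves galleries, and (2) is clear. Transposing the construction gives (3).

We construct the inverse. A collar $M$ preserves $U^-_{>0}B$, and a power of $M$ lies in $G_{>0}$. By Theorem \ref{lusztig}(3), $M$ fixes a unique flag $\eta B$ with $\eta\in U^-_{>0}$. Since $\eta B=p\,\cj h{(q\eta)}B$, Lemma \ref{apex}(2) shows that $u_0=\eta^{-1}*p$ is positive. The element $\eta^{-1}M\eta$ lies in $B$ and sends $B^-$ to $u_0B^-$. So it equals $u_0t$ with $t\in H$. The same argument for $M^\top$ gives $\mu\in U_{>0}$ and a positive word $w$ with $\mu M\mu^{-1}=t'w$.

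Rewrite $\mu\eta=\nu\sigma n_0$ with $\nu\in U^-_{>0}$, $\sigma\in H_{>0}$ and $n_0\in U_{>0}$. Comparing Gauss decompositions in $t'w\,\nu\sigma n_0=\nu\sigma n_0\,u_0t$ shows that $t'=t$, and that $n_0,\nu$ satisfy \eqref{diagonalize} for $u_0,w$. In particular $(\alpha_i(t)-1)\chi_i(n_0)=\chi_i(u_0)>0$, so $t\in H_{>1}$. The split collar $(t,\cj\sigma u_0,w)$ is sent to $M$, with $b=\eta\sigma^{-1}$.

This preimage is unique. Indeed, Theorem \ref{lusztig}(3) determines $bB$ and $\mu$ from $M$. These determine $t$, $w$ and $\nu$, and the equation $\mu b=\nu n$ then determines $b$ and $u$.
\end{proof}

Conjugate $M$ by $H_{>0}$ so that, for each $i$, the first $x_i$-parameter of $p$ is $1$. Let $[M]$ be the list of the remaining parameters, including the $\alpha_i(h)$. Define $[t,u]$ and $[t,w]$ likewise, normalizing $u$ and $w$ independently of each other. We call them the \emph{halves} of the collar. Note that $[M]$ is determined by the $G$-conjugacy class of the element $M$ with its two galleries.

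\begin{lem}\label{moves}
Let $M$ correspond to $(t,u,w)$, and $M'$ to $(t,\cj\sigma u,w)$, where $\sigma\in H_{>0}$.
\begin{enumerate}
\item If $\sigma=t$, then $[M']\asymp[M]$.
\item If $\sigma$ stays in a fixed compact set, then $[M']\approx[M]$.
\end{enumerate}
\end{lem}
\begin{proof}
In (1), the left gallery is translated by the monodromy and the right gallery is unchanged. So, up to $H_{>0}$, the collar $M'$ is obtained by rewriting $p^{-1}Mp=hqp$. In (2), $(u,n)$ is replaced by $(\cj\sigma u,\cj\sigma n)\approx(u,n)$, and Proposition \ref{split}(2) applies.
\end{proof}

\subsection{Length, twist and the Coxeter collar}
Define the \emph{length} $\ell\in\mathfrak a_+^\circ$ and the \emph{twist} $\tau\in\R^r$ of a collar by
\[
\ell=\log t,\qquad \tau_i=\log\bigl(\chi_i(n)\chi_i(\nu)\bigr).
\]
By \eqref{diagonalize},
\begin{equation}\label{twist}
\chi_i(u)\chi_i(w)=(\alpha_i(t)-1)^2e^{\tau_i}.
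\end{equation}

\begin{defn}
The \emph{Coxeter collar} $\bar M$ of $M$ is the collar corresponding to $(t,\bar u,\bar w)$, where
\[
\bar u=x_1(\chi_1(u))\cdots x_r(\chi_r(u)),\qquad \bar w=y_r(\chi_r(w))\cdots y_1(\chi_1(w)).
\]
\end{defn}

Thus $\bar M=x_1(p_1)\cdots x_r(p_r)\,\bar h\,y_r(q_r)\cdots y_1(q_1)$, and $[\bar M]=(\alpha_i(\bar h),\,p_iq_i)_{1\leq i\leq r}$.

\begin{cor}\label{toda}
The list $[\bar M]$ depends only on $(\ell,\tau)$. The resulting map $D:\mathfrak a_+^\circ\times\R^r\to\R_{>0}^{2r}$ is a continuous bijection.
\end{cor}
\begin{proof}
By \eqref{twist}, the pairs $(\ell,\tau)$ parametrize the split collars of this type modulo $H_{>0}$. Apply Proposition \ref{split}.
\end{proof}

\begin{rem}
For $PGL_2(\R)$, with $\alpha(t)=e^\ell$, formula \eqref{commute} gives
\[
D(\ell,\tau)=\left(\frac{\cosh^2(\tau/2)}{\cosh^2((\tau+\ell)/2)},\ \frac{\sinh^2(\ell/2)}{\cosh^2((\tau+\ell)/2)}\right).
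\]
For $\ell\geq1$ its logarithm is $(|\tau|-|\tau+\ell|,\ |\ell|-|\tau+\ell|)+O(1)$. This PL expression maps the classical Dehn--Thurston factor $\R^2/\{\pm1\}$ bijectively onto $\R^2$.
\end{rem}

\section{Uniform estimates and the collar theorem}

For a word $u$ and $t\in H_{>0}$, put $u_{(k)}=u\;\cj tu\cdots\cj{t^{k-1}}u$. Thus $(ut)^k=u_{(k)}t^k$.

\subsection{Two estimates independent of the eigenvalues}
The first estimate says that $(ut)^kB^-$ approaches $B$ at least at the rate $1/k$, however close $t$ is to a wall.

\begin{lem}\label{attraction}
There is an integer $m$, depending only on $G$, with the following property. If $u$ is a positive full $x$-word, $t\in H_{>1}$ and $k>m$, then $u_{(k)}\in U_{>0}$ and
\[
\chi_i\bigl(u_{(k)}^\flat\bigr)\,\chi_i(u)\leq\frac{m+1}{k-m}\qquad\text{for all }i .
\]
\end{lem}
\begin{proof}
Let $\omega_i$ be the fundamental weights. Take $m$ at least as large as the length of $w_0$ and the heights of all $\omega_i-w_0\omega_i$. Then $u_{(k)}\in U_{>0}$ by Theorem \ref{lusztig}(1).

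Fix $i$, and consider the Lie algebra module of highest weight $\omega_i$. Write $\langle A\rangle$ for the matrix coefficient of an operator $A$ from the lowest to the highest weight vector, normalized to be positive on $U_{>0}$. Let $E_j$ be the Chevalley generators. For $v\in U_{>0}$, the equation $vB^-=v^\flat B$ gives $\chi_i(v^\flat)=\langle E_iv\rangle/\langle v\rangle$.

For a sequence $\mathbf j=(j_1,j_2,\dots)$, put $c(\mathbf j)=\langle E_{j_1}E_{j_2}\cdots\rangle$. These numbers are nonnegative, because a generalized minor of an arbitrary $x$-word is a polynomial with nonnegative coefficients in the parameters \cite[Theorem 5.8]{BZ01}. Expand a word $v$ as a series in noncommuting variables $E_j$, and let $S(v;\mathbf j)$ be the coefficient of $E_{j_1}E_{j_2}\cdots$. For positive $v$,
\[
\langle E_iv\rangle=\sum_{\mathbf j}c(i\mathbf j)\,S(v;\mathbf j),\qquad
\langle v\rangle\geq\sum_{\mathbf j}c(i\mathbf j)\,S(v;i\mathbf j).
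\]
Only sequences $\mathbf j$ of length at most $m$ contribute. It therefore suffices to prove, for those sequences, that
\begin{equation}\label{prepend}
S(u_{(k)};i\mathbf j)\geq\frac{k-m}{m+1}\,\chi_i(u)\,S(u_{(k)};\mathbf j).
\end{equation}

Summing over the decompositions of $\mathbf j$ into nonempty consecutive blocks, we have
\[
S(u_{(k)};\mathbf j)=\sum_{\mathbf j=\mathbf j_1\cdots\mathbf j_s}\ \prod_{l}S(u;\mathbf j_l)\sum_{0\leq a_1<\dots<a_s<k}\ \prod_l\beta_l(t)^{a_l},
\]
where $\beta_l$ is the sum of the simple roots in $\mathbf j_l$. Put $a_0=-1$ and $a_{s+1}=k$, and introduce the gaps $b_l=a_{l+1}-a_l-1$ for $0\leq l\leq s$. They range over the nonnegative integers with sum $k-s$. The additional letter $i$ can be taken from any of the first $b_0$ factors of $u_{(k)}$, each time with coefficient at least $\chi_i(u)$. So $S(u_{(k)};i\mathbf j)$ is at least $\chi_i(u)$ times the same sum with the weight $b_0$ inserted.

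For a fixed decomposition, $\prod_l\beta_l(t)^{a_l}$ is a constant multiple of $\prod_l\theta_l^{b_l}$, where $\theta_l=\prod_{l'>l}\beta_{l'}(t)$. Since $\theta_0\geq\theta_l$,
\[
(b_0-b_l)\bigl(\theta_0^{b_0}\theta_l^{b_l}-\theta_0^{b_l}\theta_l^{b_0}\bigr)\geq0 .
\]
Exchanging $b_0$ and $b_l$ thus shows that the weighted mean of $b_0$ is at least that of $b_l$. Hence it is at least $(k-s)/(s+1)\geq(k-m)/(m+1)$. This proves \eqref{prepend}.
\end{proof}

The element $n$ that diagonalizes $ut$ is unbounded near the walls. The second estimate says that two elements $ut$ and $u't$ with the same potentials are nevertheless conjugate by a bounded element.

\begin{lem}\label{conjugacy}
Let $\mathcal K=\{u\in U_{\geq0}:\chi_i(u)=1\text{ for all }i\}$. There is a compact set $\mathcal C\subset UH_{>0}$ such that, for all $u,u'\in\mathcal K$ and $t\in H_{>1}$, some $\beta\in\mathcal C$ satisfies $u\,\beta=\cj{t^{-1}}\beta\;u'$.
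\end{lem}
\begin{proof}
For $z\in[0,1]^r$, let $\phi_z$ be the endomorphism of $UH_{>0}$ that fixes $H_{>0}$ and multiplies the root space of $\sum k_i\alpha_i$ by $\prod z_i^{k_i}$. When $z_i=\alpha_i(t)^{-1}$, it is conjugation by $t^{-1}$. The formula $u\cdot\beta=\phi_z(\beta)^{-1}u\beta$ defines a right action of $UH_{>0}$ on $U$. Let $U^\circ\subset U$ be the connected open set where all $\chi_i>0$.

We claim that the orbit map of each $u\in U^\circ$ is a submersion. Its differential at the identity is $\mathrm{Ad}_u-\phi_z:\mathfrak b\to\mathfrak u$. Let $L$ be the Levi subgroup whose simple roots are those with $z_i=1$, and let $\mathfrak r\subset\mathfrak u$ be the sum of the root spaces outside $L$. On $\mathfrak r$ the differential is triangular with respect to height, with nonzero diagonal entries $1-\prod z_i^{k_i}$. On the quotient by $\mathfrak r$ it is $\mathrm{Ad}_{u_L}-1:\mathfrak b_L\to\mathfrak u_L$, where $u_L$ is the Levi component of $u$. This map is onto, because $u_L$ is regular unipotent and so has an open orbit in $U\cap L$ under $B\cap L$. The claim follows.

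For each $z$, the orbits therefore meet $U^\circ$ in open sets, and $U^\circ$ lies in a single orbit. By the implicit function theorem, the equation $u\cdot\beta=u'$ has a continuous solution $\beta(z,u,u')$ near every point of $[0,1]^r\times\mathcal K\times\mathcal K$. This set is compact, since each element of $\mathcal K$ is the value of a reduced word with parameters in $[0,1]$. Finitely many local solutions give $\mathcal C$.
\end{proof}

\subsection{The halves of a collar}
Let $M=phq$ be a collar, and let $\eta B$ be its fixed flag with $\eta\in U^-_{>0}$. After conjugating its split form by $H_{>0}$, we have
\[
\eta^{-1}M\eta=ut,\qquad p=\eta*u .
\]
Rewrite $M^N$ with the $x$-letters first. They form a word $P_N$, which is subtraction-free in $M$. Comparing left galleries gives $P_N=\eta*u_{(N)}$, and $P_N$ is a prefix of $P_{N+1}$. For $N>m$ put
\[
\zeta_N=P_N^\flat,\qquad \varepsilon_N=u_{(N)}^\flat .
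\]
Both $\zeta_N$ and $\eta\varepsilon_N$ send $B$ to $M^NB^-$, so they are equal. Applying Lemma \ref{attraction} to the word $u_{(K)}$ and the element $t^K$, we obtain
\begin{equation}\label{approx}
\eta=\zeta_N\,\varepsilon_N^{-1},\qquad
\chi_i(\varepsilon_N)\,\chi_i(u_{(K)})\leq\frac{m+1}{k-m}\quad\text{for }N=Kk,\ k>m .
\end{equation}
Each $x_i$- or $y_i$-parameter of a positive word is at most its $\chi_i$. So \eqref{approx} lets us apply Lemma \ref{apex}(3) to $\varepsilon_N^{-1}$.

\begin{prop}\label{halves}
The parameters of $M$ control $t$ and the parameters of $u=\eta^{-1}*p$. In particular, $[t,u]\preceq[M]$ and $[t,w]\preceq[M]$.
\end{prop}
\begin{proof}
Take $K=2$ and a large fixed $k$ in \eqref{approx}. By Lemma \ref{apex}(3),
\[
u_{(2)}\approx\varepsilon_N^{-1}*u_{(2)}=\zeta_N^{-1}*P_2 .
\]
Write $P_N=P_2P'$. Then $P'\in U_{>0}$ and $\zeta_NB=P_2\,(P')^\flat B$. By Lemma \ref{apex}(2), the word $\zeta_N^{-1}*P_2$ is subtraction-free in $M$. The word $u_{(2)}=u\,\cj tu$ contains $u$, and each $\alpha_i(t)$ is a ratio of two of its parameters. The assertion for $w$ follows by transposition.
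\end{proof}

\subsection{Exchanging one half}
\begin{prop}\label{exchange}
Let $M$ and $M'$ correspond to $(t,u,w)$ and $(t,u',w)$, where $\chi_i(u)=\chi_i(u')$ for all $i$. The words $u$ and $u'$ may have different types. Then
\[
[M']\preceq\bigl([M],[t,u']\bigr).
\]
\end{prop}
\begin{proof}
Conjugate the split collars so that $\chi_i(u)=\chi_i(u')=1$, and conjugate $M$ so that $p=\eta*u$. Call a quantity \emph{controlled} if it is controlled by $([M],[t,u'])$. By Proposition \ref{halves}, the parameters of $M$, $t$, $u$ and $u'$ in this normalization are controlled. The element $\eta n^{-1}$ carries $t$ and the galleries of $(t,u,w)$ to $M$ and its galleries.

\emph{Step 1: a bounded twist.} Take $\beta=n_1\sigma$ as in Lemma \ref{conjugacy}, with $n_1\in U$ and $\sigma\in H_{>0}$ in fixed compact sets. Put $n_0=\cj{t^{-1}}n_1$ and $\hat u=\cj\sigma u'\approx u'$. Then $un_1=n_0\hat u$. Hence $\hat n=nn_0$ satisfies $\hat n\hat u=\cj t{\hat n}$, so it is the solution of \eqref{diagonalize} for $\hat u$.

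\emph{Step 2: a positive word joining the two left galleries.} The element $n_1$ is the value of an $x$-word of a fixed type with bounded real parameters. Indeed, the products $v_1^{-1}v_2$, with $v_1,v_2$ in a relatively compact open subset of $U_{>0}$, fill a neighborhood of $1$. A suitable $H_{>0}$-conjugate of this neighborhood contains any given compact set.

Let $e=\cj t{\hat u_{(K)}}$. The numbers $\chi_i(\cj t{\hat u})$ are bounded below by a positive constant. By Lemma \ref{attraction}, the parameters of $e^\flat$ are therefore $O(1/K)$. Fix $K$ so large that Lemma \ref{apex}(3), with $x$ and $y$ exchanged, applies to $n_1$ and $e^\flat$. It gives $n_1e^\flat B=e'B$, where $e'\in U^-_{>0}$ and $e'\approx e^\flat$. By Theorem \ref{lusztig}(2), the element $z=n_1e$ lies in $U_{>0}$, and $z\approx e$ in the coordinates of $U_{>0}$. Thus
\[
v=u\cdot z\cdot\cj{t^{K+1}}{\hat u}
\]
is a positive word of fixed type with controlled parameters.

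We have $uz=n_0\hat u_{(K+1)}$, and so $nuz=\cj{t^{K+1}}{\hat n}$. After translation by $n$, the part of the gallery of $v$ that comes from its last block is therefore the left gallery of $(t,\cj{t^{K+1}}{\hat u},w)$.

\emph{Step 3: passing to the frame of $M$.} For some constant $C$,
\[
\chi_i(v)=\chi_i(n_0)+\chi_i(\hat u_{(K+2)})\leq C\,\chi_i(u_{(K+2)}).
\]
Take $N=(K+2)k$ in \eqref{approx}, with $k$ large and fixed. Lemma \ref{apex}(3) gives $\varepsilon_N^{-1}*v\approx v$. By Lemma \ref{apex}(1),
\[
\eta*v=\zeta_N*(\varepsilon_N^{-1}*v)\approx\zeta_N*v .
\]
Hence $\eta*v$ is controlled.

\emph{Step 4: the new collar.} Write $\eta*v=a\,\hat p$, where $\hat p$ is the last block. Rewrite $Ma=a'\,\hat h\,\hat q$. Then $\hat p$, $\hat h$ and $\hat q$ are controlled. By Step 2 we have $a\hat pB^-=MaB^-$, so $a'=a\hat p$ in $U$. It follows that
\[
\hat M=a^{-1}Ma=\hat p\,\hat h\,\hat q
\]
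is a collar. The element $a$ carries its left gallery to the last part of the gallery of $\eta*v$, and its right gallery to that of $M$. So $\hat M$ corresponds, up to $H_{>0}$, to $(t,\cj{t^{K+1}}{\hat u},w)$. Applying Lemma \ref{moves}(1) $K+1$ times and Lemma \ref{moves}(2) once gives $[M']\preceq[\hat M]$.
\end{proof}

\begin{thm}[Collar theorem]\label{collarthm}
For collars of any fixed type,
\[
[M]\asymp\bigl([t,u],\,[t,w],\,D(\ell,\tau)\bigr).
\]
\end{thm}
\begin{proof}
The halves are controlled by $[M]$, by Proposition \ref{halves}. The lists $[t,\bar u]$ and $[t,\bar w]$ consist only of the $\alpha_i(t)$. Apply Proposition \ref{exchange} and then its transpose to
\[
(t,u,w)\longrightarrow(t,\bar u,w)\longrightarrow(t,\bar u,\bar w).
\]
This gives $D(\ell,\tau)=[\bar M]\preceq[M]$. The same two exchanges in the reverse direction give $[M]\preceq([\bar M],[t,w],[t,u])$.
\end{proof}

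\section{Proof of the main theorem}

From now on all lists are functions on $\Hit_G(\Sigma)$. A tuple of points of $\partial\pi_1(\Sigma)$ stands for its image under $\xi$.

\subsection{Coordinates attached to a multicurve}
Let $\bc$ be a nonempty multicurve and let $c\in\bc$. Orient $c$ and choose a lift, with corresponding deck transformation $\gamma$. The piece on the left of this lift has $\gamma^+$ as a vertex, and the piece on the right has $\gamma^-$. We call the other vertices of these two pieces the \emph{left} and \emph{right vertices} of the lift.

Choose left vertices $z_0,\dots,z_k=\gamma z_0$ and right vertices $z'_0,\dots,z'_l=\gamma z'_0$, each ordered from $\gamma^-$ to $\gamma^+$. Extend both sequences $\gamma$-periodically. By positivity of $\xi$, we may conjugate $\rho$ so that $\rho(\gamma)=t\in H_{>1}$ and
\[
\xi(z_j)=n\,u_1\cdots u_jB^-\quad(0\leq j\leq k),\qquad \xi(z'_j)=\nu^{-1}t\,w_1\cdots w_jB\quad(0\leq j\leq l),
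\]
with $n,u_j\in U_{>0}$ and $\nu,w_j\in U^-_{>0}$. Put $u=u_1\cdots u_k$ and $w=w_1\cdots w_l$. Equivariance of $\xi$ gives \eqref{diagonalize}. We thus obtain a split collar $(t,u,w)$ and a collar $M=phq$.

The words $u\,\cj tu$, $w\,\cj tw$ and $p\,\cj hq\,\cj hp\,\cj{h^2}q$ are strip parameters for three polygons. By Section \ref{FGfacts},
\begin{equation}\label{tuples}
\begin{gathered}
{}[t,u]\asymp(\gamma^+,z_0,\dots,z_{2k}),\qquad [t,w]\asymp(\gamma^-,z'_0,\dots,z'_{2l}),\\
[M]\asymp(z_0,\dots,z_{2k},z'_{2l},\dots,z'_0).
\end{gathered}
\end{equation}
Longer strips show that $[M]$ controls every finite tuple of the points $z_j,z'_j$.

The length $\ell_c$ and the twist $\tau_c$ of this collar depend only on the \emph{reference vertices} $z_0$ and $z_0'$. Put $D_c=D(\ell_c,\tau_c)$, and define
\[
\Psi_{\bc}=\bigl((X_Y)_{Y\subset\Sigma\setminus\bc},\ (D_c)_{c\in\bc}\bigr).
\]
Call a finite tuple \emph{$\bc$-local} if it consists of vertices of a single piece, or of left and right vertices of a single lift.

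\begin{lem}\label{local}
The list $\Psi_{\bc}$ controls every $\bc$-local tuple, and it is controlled by finitely many of them. In particular, up to $\asymp$ it is independent of the triangulations, orientations and reference vertices.
\end{lem}
\begin{proof}
A tuple in a single piece is controlled by some $X_Y$. Given a tuple of left and right vertices of a lift, enlarge the sequences $(z_j)$ and $(z_j')$ so that they contain it, keeping $z_0$ and $z'_0$. This does not change $D_c$. By \eqref{tuples}, the halves of the enlarged collar are controlled by the $X_Y$. By Theorem \ref{collarthm}, $\Psi_{\bc}$ controls this collar, and hence the tuple.

Conversely, $X_Y$ consists of coordinates of $\bc$-local tuples. By Theorem \ref{collarthm} and \eqref{tuples}, each $D_c$ is controlled by one such tuple.
\end{proof}

\subsection{Cutting along one more curve}
\begin{prop}\label{cutting}
Let $\bc'=\bc\sqcup\{c\}$ be a multicurve, with $\bc$ nonempty. Suppose that every component of $\Sigma\setminus\bc'$ adjacent to $c$ is also adjacent to a curve of $\bc$. Then $\Psi_{\bc}\asymp\Psi_{\bc'}$. Moreover $D_c\preceq X_Y$, where $Y$ is the component of $\Sigma\setminus\bc$ containing $c$.
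\end{prop}
\begin{proof}
Regard $Y$ as a punctured surface. By hypothesis, the two sides of $c$ can be joined to punctures of $Y$ by disjoint arcs. Pushing $c$ along these arcs gives ideal loops $e_L$ and $e_R$. They bound an annulus around $c$ with one marked point on each boundary component. If $Y$ is a once-punctured torus, the two loops are identified.

Extend these loops to an ideal triangulation of $Y$. The annulus then consists of two triangles. Cutting along $c$ replaces them by two self-folded triangles, and gives a triangulation of $Y\setminus c$. Let $M$ be the collar with $k=l=1$ whose reference vertices $z_0,z_0'$ are the ends of a lifted interior edge of the annulus.

We compare $X_Y$ with $X_{Y\setminus c}$. The coordinates outside the annulus are the same. By \eqref{tuples}, those in the interior of the annulus are equivalent to $[M]$. Those in the interiors of the self-folded triangles are equivalent to $[t,u]$ and $[t,w]$.

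It remains to compare the coordinates on $e_L$ and $e_R$. In one triangle adjacent to the lift $z_0z_1$ of $e_L$, cutting replaces the third vertex by $\gamma^+$. We may number the right vertices so that the replaced vertex is $z'_0$. By \eqref{edge}, the edge coordinates are multiplied by correction factors that depend only on the flags at $z_0,z_1,z'_0,\gamma^+$. We claim that $[M]$ controls these factors.

Insert an auxiliary flag $F$ such that $(\xi(z'_0),\xi(z_0),F,\xi(z_1))$ is positive, with all coordinates on the new triangle and on the diagonal equal to $1$. This factors $p$ as $p'p''$, where $p',p''\in U_{>0}$ are subtraction-free in $p$. Proposition \ref{halves}, applied to the collar $p'p''hq$, shows that $[M]$ controls the positive quadruple $(\xi(\gamma^+),\xi(z_0),F,\xi(z_1))$. The coordinates on its diagonal $z_0z_1$ are the correction factors. This proves the claim. Reversing the orientation of $c$ gives the same statement for $e_R$.

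The collar theorem now gives
\[
X_Y\asymp\bigl(X_{Y\setminus c},[M]\bigr)\asymp\bigl(X_{Y\setminus c},D_c\bigr).
\]
By the proof of Lemma \ref{local}, the last list is independent, up to $\asymp$, of the reference vertices for $c$. Finally, for each curve of $\bc$, choose reference vertices in the pieces of $\bc'$ that come from lifts of curves of $\bc$. They serve for both multicurves, so the remaining entries of $\Psi_{\bc}$ and $\Psi_{\bc'}$ coincide.
\end{proof}

\begin{cor}\label{independent}
For any two nonempty multicurves, $\Psi_{\bc}\asymp\Psi_{\bc'}$.
\end{cor}
\begin{proof}
Any nonempty multicurve can be extended to a pants decomposition by steps allowed in Proposition \ref{cutting}. One first cuts along curves that do not separate their components, until all components are planar. After that, every further curve is allowed.

Any two pants decompositions are joined by elementary moves \cite{HT,Ha}. Such a move deletes a curve and inserts another one in the resulting one-holed torus or four-holed sphere. Proposition \ref{cutting} applies to the deletion and to the insertion. The intermediate multicurve is nonempty because $3g-3\geq3$.
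\end{proof}

\subsection{Global coordinates and the closed ball}
Let $P$ be a pair of pants. Choose $X_P$ so that the three boundary lengths are given by a linear map $\partial:\R^{\dim G}\to\mathfrak a^3$ of $\log X_P$. This map is onto. Indeed, at a principal Fuchsian representation with hyperbolic boundary, $H^1(P,\mathfrak g)\to H^1(\partial P,\mathfrak g)$ is onto, because $H^2(P,\partial P;\mathfrak g)\cong H^0(P,\mathfrak g)^*=0$.

The group $\Lambda=\partial(\Z^{\dim G})$ therefore has finite index in the product of three copies of the coweight lattice. Choose an integral linear map $f$ such that
\[
(\partial,f):\Z^{\dim G}\longrightarrow\Lambda\oplus\Z^{\dim G-3r}
\]
is an isomorphism. For a pants decomposition $\mathcal P$, define
\[
\Phi_{\mathcal P}=\bigl((\log D_c)_{c\in\mathcal P},\ (f(\log X_P))_{P\subset\Sigma\setminus\mathcal P}\bigr).
\]
Call a list of positive functions on $\Hit_G(\Sigma)$ \emph{tame} if it is controlled by some $\Psi_{\bc}$. By Corollary \ref{independent}, it is then controlled by every $\Psi_{\bc}$.

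\begin{thm}\label{main}
\leavevmode
\begin{enumerate}
\item The map $\Phi_{\mathcal P}:\Hit_G(\Sigma)\to\R^d$ is a homeomorphism.
\item For each tame list $F$ there is a unique PL map $F^{\trop}$ on $\R^d$ such that $\log F-F^{\trop}\circ\Phi_{\mathcal P}$ is bounded.
\item Each transition map $\Phi_{\mathcal P'}\circ\Phi_{\mathcal P}^{-1}$ is at bounded distance from a unique PL homeomorphism $\Theta_{\mathcal P'\mathcal P}$. These homeomorphisms satisfy the cocycle condition.
\end{enumerate}
\end{thm}
\begin{proof}
(1) Twisting along $c$ by $\sigma\in H_{>0}$ replaces $n$ by $\cj\sigma n$ relative to $\nu$. It thus translates $\tau_c$ by $(\log\alpha_i(\sigma))_i$, and it leaves the other twists unchanged. By Theorem \ref{gluing}, the functions $(\ell_c,\tau_c)$ and $f(\log X_P)$ give a bijection
\[
\Hit_G(\Sigma)\longrightarrow(\mathfrak a_+^\circ\times\R^r)^{3g-3}\times(\R^{\dim G-3r})^{2g-2}.
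\]
By Corollary \ref{toda}, $\Phi_{\mathcal P}$ is a continuous bijection onto $\R^d$. It is a homeomorphism by invariance of domain.

(2) Proposition \ref{halves}, applied to the Coxeter collar, shows that $\ell_c$ is at bounded distance from a PL function of $\log D_c$. Each $\log X_P$ is a linear function of the $\ell_c$ and of $f(\log X_P)$. So the assertion holds for $\Psi_{\mathcal P}$. If $F\approx R\circ\Psi_{\mathcal P}$, take $F^{\trop}=R^{\trop}\circ\Psi_{\mathcal P}^{\trop}$. Uniqueness holds because a bounded PL map is zero.

(3) The list $\Psi_{\mathcal P'}$ is tame, and $\Phi_{\mathcal P'}$ is linear in $\log\Psi_{\mathcal P'}$. So (2) gives a PL map $\Theta_{\mathcal P'\mathcal P}$. Since PL maps are Lipschitz, $\Theta_{\mathcal P''\mathcal P'}\Theta_{\mathcal P'\mathcal P}-\Theta_{\mathcal P''\mathcal P}$ is bounded, and hence zero. In particular, $\Theta_{\mathcal P\mathcal P'}$ is inverse to $\Theta_{\mathcal P'\mathcal P}$.
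\end{proof}

Define $\ML_G(\Sigma)$ by identifying the copies of $\R^d$ along the maps $\Theta_{\mathcal P'\mathcal P}$. Every tame list $F$ has a tropicalization $F^{\trop}$ on $\ML_G(\Sigma)$, independent of the chart.

\begin{cor}\label{ball}
The radial compactification $\overline{\Hit}_G(\Sigma)$ of $\Hit_G(\Sigma)$ in a chart $\Phi_{\mathcal P}$ does not depend on the chart. It is a closed ball with boundary $(\ML_G(\Sigma)\setminus\{0\})/\R_{>0}$, and the action of $\Mod(\Sigma)$ extends continuously to it.
\end{cor}
\begin{proof}
Suppose that $\Phi_{\mathcal P}(\rho_j)/s_j\to\lambda\neq0$, where $s_j\to\infty$. By Theorem \ref{main}(3), $\Phi_{\mathcal P'}(\rho_j)/s_j\to\Theta_{\mathcal P'\mathcal P}(\lambda)\neq0$. So each transition map and its inverse extend continuously to the closed ball. The pull-back of a chart by a mapping class is again a chart. This gives the actions on $\ML_G(\Sigma)$ and on the ball.
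\end{proof}

\section{Applications of the main theorem}\label{applications}

\subsection{Subsurfaces and integral laminations}
For a subsurface $Y$ the list $X_Y$ is tame. We therefore have a restriction map $X_Y^{\trop}:\ML_G(\Sigma)\to\mathcal X_{G,Y}(\R^t)$. The next statement characterizes the ball without reference to our coordinates.

\begin{prop}\label{subsurfaces}
Finitely many of the maps $X_Y^{\trop}$ separate the points of $\ML_G(\Sigma)$. A sequence $\rho_j\in\Hit_G(\Sigma)$ converges to the boundary point $[\lambda]$ if and only if there are numbers $s_j\to\infty$ such that
\[
\frac1{s_j}\log X_Y(\rho_j)\longrightarrow X_Y^{\trop}(\lambda)\qquad\text{for every subsurface }Y.
\]
\end{prop}
\begin{proof}
Consider the pairs of pants of $\mathcal P$ and, for each $c\in\mathcal P$, the component of $\Sigma\setminus(\mathcal P\setminus\{c\})$ containing $c$. By Proposition \ref{cutting}, the corresponding lists $X_Y$ control $\Psi_{\mathcal P}$. Hence $\Phi_{\mathcal P}$ is at bounded distance from a PL function of these $\log X_Y$. That function is a left inverse of $(X_Y^{\trop})_Y$. This proves the first assertion and the sufficiency of the criterion. Necessity is Theorem \ref{main}(2).
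\end{proof}

Call $\lambda\in\ML_G(\Sigma)$ \emph{integral} if $X_Y^{\trop}(\lambda)\in\mathcal X_{G,Y}(\Z^t)$ for every subsurface $Y$. This condition is invariant under $\Mod(\Sigma)$.

\begin{prop}\label{integral}
In the chart $\Phi_{\mathcal P}$, the integral laminations are the points of $\Z^d$ at which the triple of tropical boundary lengths of every pair of pants lies in $\Lambda$. As $N\to\infty$, the measures
\[
N^{-d}\sum_{\lambda\ \mathrm{integral}}\delta_{\lambda/N}
\]
converge to a $\Mod(\Sigma)$-invariant measure on $\ML_G(\Sigma)$ with positive, piecewise constant density.
\end{prop}
\begin{proof}
Tropicalizations of subtraction-free maps send integer points to integer points. The list $\Psi_{\mathcal P}$ controls every $X_Y$ and is controlled by finitely many of them. So $\lambda$ is integral exactly when $\Psi_{\mathcal P}^{\trop}(\lambda)$ has integer entries. By the choice of $f$, this is the stated condition.

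On each maximal cone of linearity of $\Psi_{\mathcal P}^{\trop}$, the condition defines a subgroup of finite index in $\Z^d$. This gives the limit. Mapping classes preserve integrality and commute with scaling, so the limit is invariant.
\end{proof}

\subsection{Finite covers and length functions}
\begin{prop}\label{covers}
Let $\hat\Sigma\to\Sigma$ be a finite cover, and let $\hat{\bc}$ be the preimage of a nonempty multicurve $\bc$. Then $\Psi_{\hat{\bc}}\asymp\Psi_{\bc}$ on $\Hit_G(\Sigma)$. Consequently, restriction of representations extends to an embedding $\overline{\Hit}_G(\Sigma)\to\overline{\Hit}_G(\hat\Sigma)$.
\end{prop}
\begin{proof}
The two surfaces have the same universal cover, the same map $\xi$, and the same pieces and vertices. So the $\bc$-local and $\hat{\bc}$-local tuples coincide, and Lemma \ref{local} gives the first assertion.

It follows that, in charts, restriction is at bounded distance from a PL map with a PL left inverse. It therefore extends continuously to the ball, and the extension is injective on the boundary. It is injective on the interior because $\xi$ determines $\rho$.
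\end{proof}

The length spectrum compactification of \cite{Pa} is obtained by adding to $\Hit_G(\Sigma)$ the limits of the projectivized families $[(\ell_\gamma(\rho))_\gamma]$ along divergent sequences.

\begin{thm}\label{lengths}
For every $\gamma\in\pi_1(\Sigma)$ there is a PL function $i(\gamma,\cdot):\ML_G(\Sigma)\to\mathfrak a_+$ such that
\[
\sup_{\rho\in\Hit_G(\Sigma)}\bigl\|\ell_\gamma(\rho)-i(\gamma,\Phi_{\mathcal P}(\rho))\bigr\|<\infty .
\]
On integral laminations it takes values in the coweight lattice. The identity of $\Hit_G(\Sigma)$ extends to a continuous equivariant map from $\overline{\Hit}_G(\Sigma)$ onto the length spectrum compactification, sending $[\lambda]$ to $[(i(\gamma,\lambda))_\gamma]$.
\end{thm}
\begin{proof}
If $\gamma$ is simple, the functions $e^{\alpha_i(\ell_\gamma)}$ are tame by Proposition \ref{halves}. Any $\gamma\neq1$ lifts to a simple closed curve in some finite cover \cite{Sc}. By Proposition \ref{covers}, these functions are therefore tame for every $\gamma$. The first two assertions follow from Theorem \ref{main}(2) and the proof of Proposition \ref{integral}.

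Suppose that $\lambda\neq0$ and $i(\gamma,\lambda)=0$ for all $\gamma$. Then every $\ell_\gamma$ is bounded along the proper ray $s\mapsto\Phi_{\mathcal P}^{-1}(s\lambda)$. This is impossible, because a set of characters on which each length function is bounded is relatively compact \cite{Pa}. So $[(i(\gamma,\lambda))_\gamma]$ is defined on the whole boundary. The uniform estimate gives continuity, and compactness gives surjectivity.
\end{proof}

\subsection{The Fuchsian locus}
\begin{prop}
For $G=PGL_2(\R)$, the ball $\overline{\Hit}_G(\Sigma)$ is Thurston's compactification. For general $G$, the inclusion of the principal Fuchsian locus extends to an embedding of Thurston's compactification in $\overline{\Hit}_G(\Sigma)$.
\end{prop}
\begin{proof}
For $PGL_2(\R)$ the length spectrum compactification is Thurston's. We must show that the map of Theorem \ref{lengths} is injective. By \cite[Section 12]{FG}, $X_Y^{\trop}(\lambda)$ is a measured lamination on $Y$, possibly with leaves running into the holes. For $\gamma\subset Y$, the value $i(\gamma,\lambda)$ is a fixed multiple of its intersection number with $\gamma$. The orientations at the holes are determined, since the boundary lengths are nonnegative. Such a lamination is determined by its intersection numbers with closed curves, including the boundary curves \cite{FLP}. So the numbers $i(\gamma,\lambda)$ determine all restrictions of $\lambda$, and Proposition \ref{subsurfaces} applies.

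For a principal Fuchsian representation in $G$, the triangle coordinates are constants, and the $r$ coordinates on each edge all equal the $PGL_2$ coordinate. So the lists $X_Y$ for $G$ and for $PGL_2(\R)$ control each other. We conclude as in Proposition \ref{covers}.
\end{proof}

\begin{rem}
In higher rank we do not claim that the map of Theorem \ref{lengths} is injective, so our results do not say that the length spectrum compactification is itself a ball. We also do not give a description of the points of $\ML_G(\Sigma)$ by webs.
\end{rem}

\end{document}
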